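\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\diam}{\operatorname{Diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\vare}{\varepsilon}
\newcommand{\Fto}{\stackrel{\mathcal{F}}{\longrightarrow}}

\begin{document}

\title[Intrinsic Flat Limits and Ricci Flow]{Intrinsic Flat Limits of Three-Manifolds with Scalar Curvature Bounded Below are Initial Data for Ricci Flow}
\author{Claude}
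\date{Autonomous unpublished manuscript}

\begin{abstract}
Given closed oriented three-manifolds with a lower bound on scalar curvature and upper bounds on volume and diameter, we prove that any intrinsic flat limit is the initial condition of a smooth Ricci flow with the same scalar curvature bound. It is attained through $1$-Lipschitz maps at the rate $\sqrt t$. No hypothesis on Ricci curvature, entropy, minimal surfaces or topology is made. The proof rests on the fact that a Ricci flow spacetime with the metric $g(t)+(R+\frac{n}{2t})dt^2$ is an isometric filling of its initial manifold. Examples show that the $1$-Lipschitz maps cannot be avoided. As an application we solve the intrinsic flat stability problem for Perelman's volume inequality: the limits of almost extremal sequences are exactly the $1$-Lipschitz images of hyperbolic manifolds.
\end{abstract}

\maketitle

\section{Introduction}

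We describe the intrinsic flat limits of three-manifolds when the only curvature hypothesis is a lower bound on the scalar curvature $R$. Allen, Perales and Sormani \cite{APS}, and Allen and Perales \cite{AP} for manifolds with boundary, obtain intrinsic flat convergence from volume convergence and a lower bound on distances. Their aim is to prove stability theorems for scalar curvature. But scalar curvature does not bound distances from below, since tunnels and drawstrings create shortcuts at almost no cost. We show that shortcuts are the only obstacle. Up to a $1$-Lipschitz map, every limit is regularized by a smooth Ricci flow.

An integral current space $(X,d,T)$ will be called a \emph{contraction} of an oriented Riemannian manifold $N$ if there are an isometric embedding $\varphi:X\to\ell^\infty$ and a bounded $1$-Lipschitz map $u:N\to\ell^\infty$ with $\varphi_\sharp T=u_\sharp[[N]]$.

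\begin{thm}\label{main}
Suppose $M_j$ are closed, connected, oriented Riemannian three-manifolds with
\begin{equation}\label{hyp}
R\ge\kappa,\qquad \vol(M_j)\le V,\qquad \diam(M_j)\le D,
\end{equation}
and $M_j\Fto(X,d,T)$. Then there are a smooth oriented Ricci flow spacetime $\cN$ over $(0,\infty)$, a bounded map $u:\cN\to\ell^\infty$ and an isometric embedding $\varphi:X\to\ell^\infty$ such that:
\begin{enumerate}
\item Each time slice $\cN_t$ has $R\ge\kappa$ and $\vol(\cN_t)\le e^{-\kappa t}V$. Every curve of finite length in $\cN_t$ along which $R$ is bounded has a limit in $\cN_t$.
\item The coordinates of $u$ solve the heat equation, and $u$ is $1$-Lipschitz on each $\cN_t$.
\item For almost every $t$ there is an integral current $S_t$ with
\begin{equation}
u_\sharp[[\cN_t]]-\varphi_\sharp T=\partial S_t,\qquad \mass(S_t)\le3\sqrt t\,e^{|\kappa|t}\,V.
\end{equation}
\end{enumerate}
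\end{thm}

By Wenger's theorem \cite{W}, any sequence satisfying \eqref{hyp} has a convergent subsequence. The slices $\cN_t$ may be disconnected or empty. Theorem \ref{main} comes from an estimate on a single manifold, which holds in all dimensions for as long as the flow exists.

\begin{thm}\label{fill}
Let $(M^n,g)$ be closed, connected and oriented with $R\ge\kappa$. Let $\cM$ be the spacetime of its smooth Ricci flow or, if $n=3$, of its singular Ricci flow. Give $\cM$ the metric
\begin{equation}
\hat g=g(t)+\Big(R+\frac n{2t}\Big)dt^2 .
\end{equation}
\begin{enumerate}
\item Every $1$-Lipschitz map $u_0:M\to\ell^\infty$ extends by the heat equation to a bounded $1$-Lipschitz map $u:(\cM,\hat g)\to\ell^\infty$. In particular $d_{\hat g}=d_g$ on $M=\cM_0$.
\item $\vol(\cM_{\le t},\hat g)\le\sqrt{(2n+3)t}\;e^{|\kappa|t}\vol(M)$.
\item The current $u_\sharp[[\cM_{\le t}]]$ is integral, with boundary $u_\sharp[[\cM_t]]-u_{0\sharp}[[M]]$.
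\end{enumerate}
\end{thm}

So the Ricci flow is a manifold with boundary whose volume is bounded above and whose boundary distances are bounded below. In \cite{AP} these two properties are hypotheses. Here they follow from the scalar curvature bound.

Our application concerns Perelman's inequality: a closed oriented three-manifold with $R\ge-6$ has $\vol(M)\ge v_3\|M\|$ \cite{P2,KL08,AST}. Here $\|M\|$ is the simplicial volume and $v_3$ is the volume of the regular ideal tetrahedron. Hyperbolic manifolds give equality.

\begin{thm}\label{stab}
For an integral current space $(X,d,T)$ and $V>0$ the following are equivalent.
\begin{enumerate}
\item It is the intrinsic flat limit of closed, connected, oriented three-manifolds $M_j$ of uniformly bounded diameter with
\begin{equation}
R\ge-6,\qquad \vol(M_j)-v_3\|M_j\|\to0,\qquad \limsup_j\vol(M_j)\le V.
\end{equation}
\item It is a contraction of a complete oriented hyperbolic three-manifold, possibly disconnected, of volume at most $V$.
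\end{enumerate}
Here the empty manifold is allowed in (2). Moreover, let $M$ be a closed, connected, oriented hyperbolic three-manifold. The limits in (1) with $V=\vol(M)$ and $M_j\cong M\#k_j(S^2\times S^1)$, $k_j\ge0$, are exactly the contractions of $M$.
\end{thm}

Gromov \cite{G14} proposed the intrinsic flat distance of Sormani and Wenger \cite{SW} as a setting for scalar curvature bounds, and the resulting conjectures are collected in \cite{S}. The examples in \cite{BDS,BKS,Sw,KX,KSX} show that the metric of a limit can be very degenerate. The positive results are of two kinds. Some remove a bad set, as Dong and Song \cite{DS} do for the positive mass theorem. Others assume a smooth limit and volume convergence, and conclude that the scalar curvature bound persists \cite{MY,SCIF}. Theorem \ref{main} does neither.

The closest result to Theorem \ref{stab} is due to Mondal and Yau \cite{MoY}. For metrics on a fixed closed hyperbolic manifold they use Ricci flow to prove $C^0$ convergence outside sets of small volume. They have no control on the boundaries of those sets, and do not obtain intrinsic flat limits.

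Ricci flow has been started from other classes of limits. Burkhardt-Guim \cite{BG} treats $C^0$ limits and Simon and Topping \cite{ST} treat noncollapsed Ricci limits. Lee, Naber and Neumayer \cite{LNN} use the flow under an almost Euclidean entropy bound. Lai \cite{Lai} takes limits of singular Ricci flows around a region of controlled initial geometry. In our setting no region of the initial manifolds is controlled. Lakzian \cite{Lak} proved intrinsic flat continuity of the flow through rotationally symmetric neckpinches.

The proof of Theorem \ref{main} has two ingredients. The first is the inequality
\begin{equation}\label{key}
|\nabla u|^2+\frac{(\Delta u)^2}{R+n/2t}\le1
\end{equation}
for heat solutions with $1$-Lipschitz initial data, which gives Theorem \ref{fill}. On a static manifold with $\Ric\ge0$, the version without $R$ is due to Bakry and Ledoux \cite{BL}. The idea of bounding $\Delta u$ along Ricci flow by means of $R$, and of deducing distance estimates, is due to Bamler and Zhang \cite{BZ}. Their distance estimates assume a scalar curvature upper bound and an entropy bound. The metric $\hat g$ resembles the spacetime metrics of Perelman \cite{P1} and of Cabezas-Rivas and Topping \cite{CT}, where a large parameter takes the place of $n$.

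The second ingredient is that the collapsed part of the flow does not contribute to the limit current. We prove this with a Sobolev inequality that holds wherever three coordinates of $u$ have Jacobian bounded away from zero. The rest of the flow converges smoothly by Perelman's estimates.

We do not claim that $\cN$ is determined by $X$. Theorems \ref{main} and \ref{stab} are restricted to dimension three because they need a flow through singularities.

Section \ref{background} recalls what we use about currents and Ricci flow. Section \ref{examples} gives examples which show that the statements are sharp. Sections \ref{heat} and \ref{thick} develop the two ingredients. Section \ref{proofs} proves Theorems \ref{main} and \ref{fill}, together with a filling volume bound for positive scalar curvature. Section \ref{application} proves Theorem \ref{stab}. A lemma on currents is proved in Section \ref{appendix}.

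\section{Background}\label{background}

\subsection{Notation}

We write $\Box=\partial_t-\Delta$. On a spacetime, $\nabla$, $\Delta$, balls and curvatures refer to the time slices. Integrals are taken against $d\!\vol_{g(t)}\,dt$ unless $\hat g$ is mentioned. We write $\cM_I$ for the part of $\cM$ with time in $I$. A map on a Riemannian manifold is $1$-Lipschitz if it does not increase lengths of curves. Subsequences are not relabeled.

\subsection{Review of Intrinsic Flat Convergence}

We use the currents of Ambrosio and Kirchheim \cite{AK}. If $N$ is oriented and $u:N\to\ell^\infty$ is $1$-Lipschitz, then $u_\sharp[[N]]$ is integer rectifiable and has mass at most $\vol(N)$. The flat distance between integral currents $T_1,T_2$ is the infimum of $\mass(A)+\mass(B)$ over integral currents with $T_1-T_2=A+\partial B$. The intrinsic flat distance $d_{\mathcal F}$ is its infimum over isometric embeddings into a common complete space.

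If $M_j\Fto(X,d,T)$, then by \cite[Theorem 4.2]{SW} one separable space serves for the whole sequence. Hence there are isometric embeddings $\varphi_j,\varphi$ into $\ell^\infty$ with
\begin{equation}\label{common}
\varphi_{j\sharp}[[M_j]]\to\varphi_\sharp T\quad\text{in the flat distance.}
\end{equation}

A \emph{cylindrical form} on $\ell^\infty$ is a form $p\,dy^{i_1}\wedge\dots\wedge dy^{i_k}$, where the $y^i$ are the coordinates and $p$ is a polynomial in finitely many of them with rational coefficients. There are countably many such forms.

\begin{lem}\label{currents}
Consider currents supported in a fixed bounded subset of $\ell^\infty$.
\begin{enumerate}
\item Two rectifiable currents which agree on all cylindrical forms are equal.
\item Let $S_j$ be integral currents with $\mass(S_j)+\mass(\partial S_j)$ bounded. Then there is an integral current $S$ with $\mass(S)\le\liminf\mass(S_j)$ such that, along a subsequence, $\partial S_j(\omega)\to\partial S(\omega)$ for all cylindrical $\omega$.
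\end{enumerate}
\end{lem}

\subsection{A Few Words About Singular Ricci Flows}

A Ricci flow spacetime is a manifold with a time function $t$, a vector field $\partial_t$ with $\partial_tt=1$, and metrics $g(t)$ on the time slices satisfying $\mathcal L_{\partial_t}g=-2\Ric$. The integral curves of $\partial_t$ are called worldlines. Kleiner and Lott \cite[Section 1]{KL17} show that every closed oriented three-manifold is the initial slice of an oriented singular Ricci flow $\cM$. It has the following properties for each $b<\infty$.

\begin{itemize}
\item[(F1)] $R$ is bounded below and proper on $\cM_{\le b}$.
\item[(F2)] Outside a compact subset of $\cM_{\le b}$ we have $|\nabla R|\le CR^{3/2}$ and $|\partial_tR|\le CR^2$. Each such point $x$ has a backward parabolic ball of radius $R(x)^{-1/2}/C$ on which $|\Rm|\le CR(x)$.
\item[(F3)] $R$ is integrable on $\cM_{\le b}$. The function $V(t)=\vol(\cM_t)$ is absolutely continuous, and $V'(t)=-\int_{\cM_t}R$.
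\end{itemize}

These properties are trivial for a smooth flow on a closed manifold of any dimension. If $R\ge\kappa$ initially, the maximum principle gives
\begin{equation}\label{lower}
R\ge\frac{\kappa}{1-2\kappa t/n}.
\end{equation}
In particular $R\ge\kappa$, $R+\frac n{2t}>0$ and $V(t)\le e^{-\kappa t}V(0)$.

Fix a smooth $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The function $\chi_\Lambda=\zeta(R/\Lambda)$ has compact support in $\cM_{\le b}$. By (F2) and (F3), for large $\Lambda$,
\begin{equation}\label{cutoff}
|\nabla\chi_\Lambda|^2+|\partial_t\chi_\Lambda|\le CR\,1_{\{R\ge\Lambda\}},\qquad \lim_{\Lambda\to\infty}\int_{\cM_{\le b}\cap\{R\ge\Lambda\}}R=0 .
\end{equation}

\subsection{A Few Words About Ricci Flow with Surgery}\label{surgery}

We use Ricci flow with surgery in the form of \cite{P2,KL08}. Its initial metric is normalized, which can be arranged by multiplying by any sufficiently large constant. Its cutoff function $\delta(t)$ may be taken as small as we like. Surgery affects only points of very large scalar curvature. It preserves \eqref{lower} and the simplicial volume, and it decreases volume. Hamilton--Ivey pinching gives $|\Rm|\le C(R_++1/t)$.

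A point $x$ at time $t>2r^2$ is \emph{backward $r$-regular} if its injectivity radius is at least $r$ and the ball $B(x,r)$ survives throughout $[t-r^2,t]$ with $|\Rm|\le r^{-2}/3$. It is \emph{$r$-regular} if this holds on $[t-r^2,t+r^2]$. Set
\begin{equation}
\rho(x)=\sup\{r\le\sqrt t:\ \sec\ge-r^{-2}\text{ on }B(x,r)\}.
\end{equation}
This function is $1$-Lipschitz on each slice. We call $x$ \emph{$w$-thick} if $\vol B(x,\rho(x))\ge w\rho(x)^3$, and \emph{$w$-thin} otherwise. We need four results.

\begin{itemize}
\item[(P1)] As $\delta\to0$, the surgery flows from a given initial manifold subconverge to a singular Ricci flow. For all $b$ and $\Lambda$ the convergence is smooth, through time preserving diffeomorphisms between open sets which contain $\{t\le b,\ R\le\Lambda\}$ on both sides \cite[Theorem 1.3 and Section 2]{KL17}.

\item[(P2)] For each $w>0$ there are $c(w)>0$ and $t(w)<\infty$, independent of the flow, such that every $w$-thick point at a time $t\ge t(w)$ is backward $c(w)\sqrt t$-regular \cite[6.8 and 7.3]{P2}. See also \cite[Sections 81 and 89]{KL08} and \cite{Bam}.

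\item[(P3)] For each $A\ge1$ there is $K(A)$ such that the following holds if $\delta$ is smaller than a certain positive function of $A$ and $t$. If $x$ is backward $r$-regular, then on $B(x,Ar)$ the flow is $K^{-1}$-noncollapsed at scales below $r$. On that ball, $|\nabla R|\le KR^{3/2}$ and $|\partial_tR|\le KR^2$ wherever $R\ge Kr^{-2}$ \cite[6.3]{P2}, \cite[Section 84]{KL08}.

\item[(P4)] If the initial manifold is $M\#k(S^2\times S^1)$ with $M$ closed and hyperbolic, then for all large $t$ the slice has a component which, after division of the metric by $4t$, converges smoothly to $M$ \cite[Section 7]{P2}, \cite[Sections 90--92]{KL08}.
\end{itemize}

\section{Examples of Sequences with Scalar Curvature Bounded Below}\label{examples}

\subsection{Sharpness of the filling}

\begin{ex}
On the unit sphere $S^n$ put $2(n-1)t=\sin^2\theta$. Then
\[
\hat g=\cos^2\theta\,g+\tfrac n{n-1}\,d\theta^2 ,
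\]
which is almost the hemisphere. If the coefficient of $dt^2$ were multiplied by a constant less than $(n-1)/n$, then paths near the pole would shorten the distance between antipodal points.

The rate $\sqrt t$ is also optimal. The three-sphere of radius $r$ disappears at $t=r^2/4$. Any filling of it has a Lipschitz projection onto a Euclidean ball of radius $r$, so it has mass at least $cr\vol(S^3_r)$.
\end{ex}

\subsection{Every contraction is a limit}

The following version of the sewing constructions in \cite{BDS,BKS,Sw} shows that the maps $u$ in our theorems cannot be taken to be isometries.

\begin{prop}\label{tunnels}
Let $N$ be a closed oriented three-manifold with $R\ge\kappa$, and let $u:N\to\ell^\infty$ be $1$-Lipschitz. For each $\vare>0$ one can attach tunnels to $N$ to obtain a connected oriented manifold $N_\vare$ with
\[
R\ge\kappa-\vare,\qquad|\vol(N_\vare)-\vol(N)|\le\vare,\qquad\diam(N_\vare)\le2\diam u(N)+\vare,
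\]
whose intrinsic flat distance to the space determined by $u_\sharp[[N]]$ is at most $\vare$.
\end{prop}

\begin{proof}
Choose a finite $\eta$-net in $N$. For each pair of net points choose points $p,q$ within $\eta$ of them, with all chosen points distinct. Take a thin capped round cylinder with poles at distance $\|u(p)-u(q)\|+\eta$. Join its poles to $p$ and $q$ by Gromov--Lawson necks. By \cite[Section 4]{Sw} the necks can have $R\ge\kappa-\vare$, with diameter and volume as small as we wish.

Let $W\subset N$ be the complement of the removed balls. Up to an error which tends to zero with the size of the necks, a shortest path between points of $W$ is a chain of paths in $N$ and crossings of cylinders. No link of such a chain is shorter than the distance between the $u$-images of its ends. On the other hand, any two points of $W$ can be joined through the cylinder assigned to nearby net points. So for small necks
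\[
\big|d_{N_\vare}(x,y)-\|u(x)-u(y)\|\big|\le10\eta\qquad\forall x,y\in W.
\]
Hence $N_\vare$ and $\ell^\infty$ embed isometrically in a Banach space in which $x$ and $u(x)$ are within $10\eta$ for $x\in W$. The straight line homotopy on $W$ bounds the flat distance by
\[
C\eta\big(\vol(W)+\area(\partial W)\big)+\vol(N_\vare\setminus W)+\vol(N\setminus W).
\]
Choose $\eta$ small, and then the cylinders and necks small.
\end{proof}

Shortcuts also occur without a change of topology. The drawstrings of Kazaras and Xu \cite{KX}, adapted to hyperbolic manifolds in \cite{KSX}, shrink a closed geodesic.

\section{Extending Lipschitz Functions over the Flow}\label{heat}

In this section $\cM$ is as in Theorem \ref{fill}. We work on $\cM_{\le b}$ and set $P=R-\kappa+1+t$. This function is proper, and $P\ge1$ and $\Box P\ge1$.

\begin{lem}\label{max}
Let $Q$ be smooth on $\cM_{\le b}$ with $\Box Q\ge0$ and $Q\ge-C\sqrt P$. If $Q\ge0$ on $\cM_0$, then $Q\ge0$.
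\end{lem}

\begin{proof}
For $\vare>0$ the function $Q+\vare P$ is proper and bounded below, so it attains its minimum. Since $\Box(Q+\vare P)>0$, it does so at $t=0$. Let $\vare\to0$.
\end{proof}

\begin{prop}\label{extension}
Every $1$-Lipschitz function $f$ on $M$ extends to a continuous function $u$ on $\cM$ with $|u|\le\sup|f|$, which is smooth and satisfies $\Box u=0$ and \eqref{key} for $t>0$. The extension is $1$-Lipschitz for $\hat g$, and
\begin{equation}\label{hessian}
\int_{\cM_{\le b}}|\nabla^2u|^2\le e^{|\kappa|b}\vol(M).
\end{equation}
\end{prop}

\begin{proof}
Suppose first that $f$ is smooth.

\emph{Existence.} Any compact subset of $\cM_{\le b}$ has a neighborhood contained in a finite union of product regions $D_i\times[t_{i-1},t_i]$, where the $D_i$ are compact smooth domains and $D_1=M$. Solve the heat equation on these regions in turn, with zero lateral boundary values. Start from $f$, and at each $t_i$ restrict or extend by zero. The solutions are bounded by $\sup|f|$. By interior estimates and exhaustion they subconverge to a smooth solution $u$ on $\cM$. By Lemma \ref{max} it is the only bounded one.

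\emph{Gradient bound.} We have
\begin{equation}\label{bochner}
\Box|\nabla u|^2=-2|\nabla^2u|^2,
\end{equation}
and therefore $\Box\sqrt{1+|\nabla u|^2}\le0$. Local derivative estimates for the heat equation (see \cite{Hu}) on the parabolic balls in (F2) give $|\nabla u|\le C\sqrt P$. So Lemma \ref{max} applies to $\sqrt2-\sqrt{1+|\nabla u|^2}$, and $|\nabla u|\le1$. On a parabolic ball of radius $r$ as in (F2), $u$ now differs from a constant by at most $Cr$ after halving the ball, by the interior estimate for the linear equation satisfied by $du$. That estimate also gives $|\nabla^2u|\le C\sup|\nabla u|/r$. Hence $|\nabla^2u|\le C\sqrt P$.

\emph{Proof of \eqref{key}.} Put $E=t\Ric+\frac12g$. From $\Box R=2|\Ric|^2$ and $\Box\Delta u=2\langle\Ric,\nabla^2u\rangle$ we get
\begin{equation}
\Box\Big(t^2R+\frac{nt}2\Big)=2|E|^2,\qquad \Box(t\Delta u)=2\langle E,\nabla^2u\rangle .
\end{equation}
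For $s\in\R$ define
\begin{equation}
Q_s=1-|\nabla u|^2+2s\,t\Delta u+s^2\Big(t^2R+\frac{nt}2\Big).
\end{equation}
With \eqref{bochner} we find
\begin{equation}
\Box Q_s=2\,|\nabla^2u+sE|^2\ge0 .
\end{equation}
Also $Q_s\ge0$ at $t=0$, and $Q_s\ge-C\sqrt P$. By Lemma \ref{max}, $Q_s\ge0$ for every $s$. So the discriminant of this quadratic in $s$ is nonpositive, which is \eqref{key}. As $\Delta u=\partial_tu$, this says that $|du|_{\hat g}\le1$.

\emph{Proof of \eqref{hessian}.} Multiply \eqref{bochner} by $\chi^2=\chi_\Lambda^2$ and integrate by parts. Using $|\nabla u|\le1$ and
\[
|\nabla\chi^2|\,\big|\nabla|\nabla u|^2\big|\le\chi^2|\nabla^2u|^2+4|\nabla\chi|^2,
\]
we obtain
\[
\int\chi^2|\nabla^2u|^2\le\vol(M)+|\kappa|\int_0^bV(t)\,dt+\int\big(4|\nabla\chi|^2+2|\partial_t\chi|\big).
\]
The last term tends to zero by \eqref{cutoff}, and $V(t)\le e^{|\kappa|t}\vol(M)$.

Finally, a general $f$ is a uniform limit of smooth $1$-Lipschitz functions. By Lemma \ref{max} their extensions converge uniformly, and hence smoothly for $t>0$. All the conclusions pass to the limit.
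\end{proof}

\section{The Thick and Thin Parts}\label{thick}

Let $M_j$ satisfy \eqref{hyp}. Multiply the metric of $M_j$ by a constant $\lambda_j\ge j$ which makes it normalized. Run Ricci flows with surgery whose cutoff functions tend to zero and are small enough for (P3) to hold for all $A\le j$. Let $\cM^j$ be a singular Ricci flow obtained from them by (P1). Then scale back. Since $\lambda_j\to\infty$, (P2) applies at all times $t\ge a>0$ once $j$ is large.

By \eqref{cutoff} we can choose $\Lambda_j\ge j$ so that $\chi_j=\chi_{\Lambda_j}$ satisfies
\begin{equation}\label{chij}
\int_{\cM^j_{\le j}}\big(1-\chi_j+|\nabla\chi_j|\big)\le\frac1j .
\end{equation}
Let $\Omega_j=\{t\le j,\ R\le3\Lambda_j\}\subset\cM^j$. By (P1) we can choose one of the surgery flows, $\cS^j$, and identify $\Omega_j$ with a subset of it that contains $\{t\le j,\ R\le2\Lambda_j\}$. We do this so that the two metrics and the two time vector fields are $1/j$-close in $C^j$ on $\Omega_j$. The words thick, thin and regular refer to $\cS^j$.

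\subsection{The limit spacetime}

\begin{lem}\label{limit}
After passing to a subsequence there are an oriented Ricci flow spacetime $\cN$ over $(0,\infty)$, open sets $U_j$ exhausting it, and embeddings $\Psi_j:U_j\to\cS^j$ which preserve time and orientation, such that:
\begin{enumerate}
\item The pulled back metrics and time vector fields converge smoothly on compact sets.
\item For each $r>0$ there is a compact $K\subset\cN$ such that, for large $j$, $\Psi_j(K)$ contains all $r$-regular points with $t\le1/r$.
\item Every curve of finite length in a slice $\cN_t$ along which $R$ is bounded has a limit in $\cN_t$.
\end{enumerate}
\end{lem}

\begin{proof}
By Shi's estimates an $r$-regular point has a product chart of definite size, in which the metric and all its derivatives are bounded in terms of $r$. The spacetime volume of $\cS^j_{\le2/r}$ is bounded independently of $j$. So the $r$-regular points with $t\le1/r$ are covered by the middle halves of a bounded number of such charts. Pass to limits of the metrics and transition maps, and diagonalize over $r\to0$. This is the usual Cheeger--Gromov construction, and it gives (1) and (2).

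For (3), let $\gamma:[0,1)\to\cN_t$ have length at most $L$, with $R\le L$ along it. There is $r>0$ such that for large $j$ the points on the worldline of $\Psi_j(\gamma(0))$ with time within $r^2$ of $t$ are backward $r$-regular. Apply (P3) at these points with $A=(4L+2)/r$.

Fix $s<1$. For large $j$ the curve $\gamma_j=\Psi_j\circ\gamma|_{[0,s]}$ has length at most $2L$, and $R\le2L$ along it. Move it forward and backward along worldlines. While it survives with length at most $4L$, the derivative bounds in (P3) hold on its unit neighborhood. They bound $R$ for a definite time and to a definite distance from the curve, and pinching then bounds $|\Rm|$. So for a definite time this region is untouched by surgery and the length stays below $3L$.

By continuity, $\gamma_j(s)$ has a two-sided parabolic ball of definite size with bounded curvature. By the noncollapsing in (P3) it is $r'$-regular, with $r'$ independent of $s$ and $j$. By (2), $\gamma$ lies in a compact set, so it has a limit.
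\end{proof}

\subsection{The thick part converges}

Fix $I=[a,b]\subset(0,\infty)$.

\begin{lem}\label{thicklem}
For $w,\vare>0$ there is a compact $K\subset\cN$ such that, for large $j$, the $w$-thick points of $\cS^j_I$ outside $\Psi_j(K)$ have spacetime volume at most $\vare$.
\end{lem}

\begin{proof}
By (P2) the thick points lie in the set $G$ of backward $r$-regular points of $\cS^j_I$, where $r=c(w)\sqrt a$. For $m\in\mathbb N$ let $\tau=r^2/2m$. Let $Z$ consist of the points of $G$ whose worldline does not meet $G$ at any of the later times $t+k\tau$, $1\le k\le m$.

Move $Z$ backward along worldlines by the times $k\tau$, $0\le k<m$. The resulting $m$ sets are disjoint by the definition of $Z$. Each has volume comparable to that of $Z$, because $|\Rm|\le r^{-2}$ along the way. Hence $Z$ has volume at most $C/m$, which is less than $\vare$ for large $m$.

A point of $G\setminus Z$ lies on the central worldline of the backward parabolic ball of a point of $G$, at depth between $\tau$ and $r^2/2$. So it is $r'$-regular for some $r'=r'(r,m)$. Apply Lemma \ref{limit}(2).
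\end{proof}

\subsection{The thin part disappears}

Let $\pi_j:\cM^j\to\R^3$ have three components given by Proposition \ref{extension}. Let $J_j$ be the Jacobian of $\pi_j$ on the time slices. Then $|J_j|\le1$ and $|\nabla J_j|\le\sum_i|\nabla^2\pi_j^i|$.

\begin{lem}\label{thinlem}
For every $\vare>0$ there is $w>0$ such that, for large $j$, the integral of $\chi_j|J_j|$ over the $w$-thin points of $\Omega_j$ with time in $I$ is at most $\vare$.
\end{lem}

\begin{proof}
Fix $\lambda>0$ and a time $t\in I$. Let $E\subset\cM^j_t$ be a relatively compact set of finite perimeter contained in $\{J_j>\lambda\}$. The current $\pi_{j\sharp}[[E]]$ is given by a nonnegative integer valued function $\theta$ on $\R^3$, whose total variation is at most $3\area(\partial E)$. By the Euclidean Sobolev inequality,
\[
\lambda\vol(E)\le\int\theta\le\int\theta^{3/2}\le\big(3\area(\partial E)\big)^{3/2}.
\]
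The same holds in $\{J_j<-\lambda\}$. By the coarea formula, every compactly supported Lipschitz function $\phi\ge0$ which vanishes outside $\{|J_j|>\lambda\}$ satisfies
\begin{equation}\label{sobolev}
\|\phi\|_{L^{3/2}}\le C_\lambda\int|\nabla\phi| .
\end{equation}
For $\phi$ supported in $\Omega_j$ this remains true in $\cS^j_t$, with a larger constant.

Let $\psi=\chi_j(|J_j|-\lambda)_+$, regarded as a function on $\cS^j_t$. Choose a maximal family of disjoint balls $B(x_i,\rho_i/100)$, where the $x_i$ are $w$-thin and $\rho_i=\rho(x_i)$. Since $\rho$ is $1$-Lipschitz, the balls $B(x_i,\rho_i/30)$ cover the thin points. By Bishop--Gromov comparison, the balls $B_i=B(x_i,\rho_i/10)$ have universally bounded overlap.

Apply H\"older's inequality and \eqref{sobolev} to $\psi$ times a cutoff function of $B_i$. Since $\vol(B_i)<w\rho_i^3$,
\[
\int_{B(x_i,\rho_i/30)}\psi\le C_\lambda w^{1/3}\int_{B_i}\big(\rho_i|\nabla\psi|+15\psi\big).
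\]
Sum over $i$, use $\rho_i\le\sqrt b$, and integrate over $t\in I$. By \eqref{hessian} and \eqref{chij}, the integral of $|\nabla\psi|+\psi$ is bounded independently of $j$. Since $\chi_j|J_j|\le\lambda+\psi$, the integral in the statement is at most $C\lambda+C_\lambda'w^{1/3}$. Choose $\lambda$ and then $w$.
\end{proof}

\section{Proof of Main Theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{fill}]
The metric $\hat g$ is positive definite by \eqref{lower}. It is smooth up to $\cM_0$ in the variable $\sqrt t$. Part (1) follows by applying Proposition \ref{extension} to each coordinate of $u_0$. Taking $u_0$ isometric gives $d_{\hat g}\ge d_g$ on $M$, and the reverse inequality is clear.

For (2), concavity of the square root gives
\[
\sqrt{R+\frac n{2s}}\le\sqrt{\frac n{2s}}+R\sqrt{\frac s{2n}} .
\]
By (F3) and integration by parts,
\[
\vol(\cM_{\le t},\hat g)\le\int_0^t\Big(\sqrt{\frac n{2s}}\,V-\sqrt{\frac s{2n}}\,V'\Big)ds\le\int_0^t\frac{n+1/2}{\sqrt{2ns}}\,V\,ds .
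\]
Now use $V(s)\le e^{|\kappa|t}\vol(M)$ and $(2n+1)^2/2n\le2n+3$.

For (3), apply Stokes' theorem to the compactly supported current $\chi_\Lambda[[\cM_{\le t}]]$. Its boundary is $\chi_\Lambda[[\cM_t]]-[[M]]$ plus an error of mass at most $C\int|d\chi_\Lambda|_{\hat g}\,d\!\vol_{\hat g}$. For large $\Lambda$ the support of $d\chi_\Lambda$ stays a fixed distance from $t=0$, so $R+n/2t$ is comparable to $R$ there. By \eqref{cutoff} we have $|d\chi_\Lambda|_{\hat g}\le C\sqrt R$, and the error is at most $C\int_{\{R\ge\Lambda\}}R\to0$. Push forward by $u$ and let $\Lambda\to\infty$. The current $u_\sharp[[\cM_{\le t}]]$ is integer rectifiable and its boundary has finite mass, so it is integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $T=0$, take $\cN$ empty. Otherwise take $\varphi_j,\varphi$ as in \eqref{common}. The sets $\varphi_j(M_j)$ approach the support of $\varphi_\sharp T$ and have diameter at most $D$, so they are uniformly bounded. Extend $\varphi_j$ to $u_j:\cM^j\to\ell^\infty$ by Theorem \ref{fill}.

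Let $\cN$ be given by Lemma \ref{limit}. Part (1) follows from that lemma and \eqref{lower}. For compact $K\subset\cN$ and large $j$ we have $\Psi_j(K)\subset\Omega_j$. By interior estimates, each coordinate of $u_j\circ\Psi_j$ converges smoothly on compact sets along a subsequence. The limit $u$ satisfies (2).

Write $T^j_t=u_{j\sharp}[[\cM^j_t]]$ and fix a cylindrical $3$-form $\omega$. We claim that for every $I=[a,b]$,
\begin{equation}\label{claim}
\int_I\big|T^j_t(\omega)-u_\sharp[[\cN_t]](\omega)\big|\,dt\to0 .
\end{equation}
We have $T^j_t(\omega)=\int_{\cM^j_t}p(u_j)J_j$, where $p(u_j)$ is uniformly bounded and $J_j$ is the Jacobian of three coordinates of $u_j$.

Given $\vare>0$, choose $w$ by Lemma \ref{thinlem} and then $K$ by Lemma \ref{thicklem}. Enlarge $K$ so that $\cN_I\setminus K$ has volume at most $\vare$. By those lemmas and \eqref{chij}, the integral of $|J_j|$ over $\cM^j_I\setminus\Psi_j(K)$ is at most $C\vare$ for large $j$. On $K$ the pulled back integrands converge uniformly. This proves \eqref{claim}.

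There are countably many $\omega$. So, along a subsequence, for almost every $t$ we have $T^j_t(\omega)\to u_\sharp[[\cN_t]](\omega)$ for all $\omega$. Fix such a $t$. By Theorem \ref{fill},
\[
T^j_t-\varphi_{j\sharp}[[M_j]]=\partial S^j_t,\qquad\mass(S^j_t)\le3\sqrt t\,e^{|\kappa|t}V,
\]
and the masses of the boundaries are bounded. Lemma \ref{currents}(2) gives an integral current $S_t$ with the same mass bound. By \eqref{common}, $\partial S_t$ agrees with $u_\sharp[[\cN_t]]-\varphi_\sharp T$ on all cylindrical forms. By Lemma \ref{currents}(1) the two are equal.
\end{proof}

When the scalar curvature is positive the flow disappears, and Theorem \ref{fill} bounds Gromov's filling volume \cite{G83}. For comparison, the hemisphere fills the unit sphere with volume $\frac23\vol(S^3)$.

\begin{cor}
If $M^3$ is closed, connected and oriented with $R\ge6$, then any isometric image of $[[M]]$ in $\ell^\infty$ bounds an integral current of mass at most $\sqrt{2/3}\,\vol(M)$.
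\end{cor}

\begin{proof}
Put $4t=\sin^2\theta$. By \eqref{lower} we have $R\ge\sigma:=6/\cos^2\theta$. So $v=V/\cos^3\theta$ is nonincreasing, $\int_{\cM_t}(R-\sigma)=-v'\cos^3\theta$, and $\cM_{1/4}$ is empty. Let $\beta=\sigma+\frac3{2t}=6/(\sin\theta\cos\theta)^2$ and
\[
G(t)=\int_t^{1/4}\sqrt\beta\,\cos^3\theta\,dt=\sqrt{3/2}\int_\theta^{\pi/2}\cos^3\ \ge\ \sqrt{3/2}\,\frac{\cos^4\theta}4\ \ge\ \frac{\cos^3\theta}{2\sqrt\beta}.
\]
Since $\sqrt{R+3/2t}\le\sqrt\beta+(R-\sigma)/2\sqrt\beta$, integration by parts gives
\[
\vol(\cM,\hat g)\le G(0)v(0)+\int_0^{1/4}v'\Big(G-\frac{\cos^3\theta}{2\sqrt\beta}\Big)dt\le\sqrt{2/3}\,\vol(M).\qedhere
\]
\end{proof}

\section{Application to Intrinsic Flat Stability of Perelman's Volume Inequality}\label{application}

We use two facts about hyperbolic three-manifolds \cite[Chapters 5 and 6]{Th}. First, a sequence of complete ones with bounded volume has a subsequence which converges geometrically, with no loss of volume. Second, every complete one of finite volume is such a limit of closed ones, by Dehn filling.

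\begin{proof}[Proof of Theorem \ref{stab}]
\emph{(1) implies (2).} We may assume $T\ne0$. Let $\cS^j$, $\cN$ and $u$ be as in the proof of Theorem \ref{main}. On $\cS^j$ we have $R\ge-6/(1+4t)$. Let $v_j(t)=(1+4t)^{-3/2}\vol(\cS^j_t)$. This function decreases at surgeries, and between them
\[
v_j'=-(1+4t)^{-3/2}\int_{\cS^j_t}\Big(R+\frac6{1+4t}\Big)\le0 .
\]
Perelman's inequality, applied to the rescaled slice, gives $v_j(t)\ge v_3\|M_j\|$. Therefore
\begin{equation}\label{pinch}
\int_{\cS^j}(1+4t)^{-3/2}\Big(R+\frac6{1+4t}\Big)\le\vol(M_j)-v_3\|M_j\|\to0 .
\end{equation}
So $R=-6/(1+4t)$ on $\cN$. The equation $\Box R=2|\Ric|^2$ then forces the traceless Ricci tensor to vanish, so $\cN_t$ has constant curvature. It is complete by Theorem \ref{main}(1). Dividing its metric by $1+4t$ gives a complete hyperbolic manifold $H_t$ of volume at most $V$, on which $u$ is $\sqrt{1+4t}$-Lipschitz.

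Choose $t_i\to0$ for which Theorem \ref{main}(3) holds. Along a subsequence, $H_{t_i}$ converges geometrically to some $H$ with no loss of volume. By the Arzel\`a--Ascoli theorem the coordinates of $u|_{H_{t_i}}$ converge locally uniformly to those of a bounded $1$-Lipschitz map $u_0:H\to\ell^\infty$. By weak continuity of Jacobians, $u_\sharp[[H_{t_i}]]\to u_{0\sharp}[[H]]$ on cylindrical forms. These currents also converge to $\varphi_\sharp T$. So $\varphi_\sharp T=u_{0\sharp}[[H]]$ by Lemma \ref{currents}.

\emph{The case $M_j\cong M\#k_j(S^2\times S^1)$.} We show that $H_t=M$ for every $t$. Fix a small $\eta>0$. Call a time $t$ \emph{good} for $j$ if $\cS^j_t$ has a component which, after division of the metric by $1+4t$, is $\eta$-close to $M$ in $C^2$. By (P4), for each $j$ all large times are good.

Let $t_j\ge a>0$ be good times. The points of these components are $w$-thick with $w=w(M)$. By (P2) the components survive with curvature at most $C/t_j$ on $[(1-c^2)t_j,t_j]$, where $c=c(w)$. After rescaling by $t_j$ they subconverge to a Ricci flow on $M$. The estimate \eqref{pinch} holds after this rescaling, up to a factor depending on $a$. So the limit has constant curvature, and by Mostow rigidity it is the expanding hyperbolic flow on $M$. Thus for large $j$ all times in $[(1-c^2/2)t_j,t_j]$ are good.

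Let $b_j$ be the supremum of the times which are not good, or $0$ if there are none. If $b_j\ge a>0$ along a subsequence, the previous paragraph with $t_j=b_j/(1-c^2/4)$ gives a contradiction. So $b_j\to0$. Now fix $t$ and apply that paragraph with $t_j$ equal to a constant slightly larger than $t$. It shows that $H_t$ has a component isometric to $M$. The orientations agree by uniqueness of the oriented prime decomposition. Since $\vol(H_t)\le\vol(M)$, there is no other component. Hence $H=M$.

\emph{(2) implies (1).} If $H$ is empty, use shrinking round spheres. Suppose next that $H$ is closed and $\varphi_\sharp T=u_\sharp[[H]]$. Apply Proposition \ref{tunnels} with $\vare=1/j$, and multiply the metrics by $1+\vare/6$ to get $R\ge-6$. Tunnels do not change the simplicial volume, and $v_3\|H\|=\vol(H)$. So these manifolds satisfy (1). If $H=M$, they are diffeomorphic to $M\#k_j(S^2\times S^1)$.

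If $H$ has cusps, choose compact cores $K_i$ which exhaust $H$ and are bounded by cusp tori. Choose closed Dehn fillings $H_i$ in which $K_i$ embeds with distances in each component distorted by a factor at most $1+1/i$, and with $\vol(H_i\setminus K_i)\to0$. Extend $u/(1+1/i)$ from $K_i$ to uniformly bounded $1$-Lipschitz maps $u_i:H_i\to\ell^\infty$. On $K_i$ the straight line homotopy to $u$ has mass $O(1/i)$, and the complements have small volume. So $u_{i\sharp}[[H_i]]\to u_\sharp[[H]]$ in the flat distance. Apply the closed case to each $H_i$ and take a diagonal sequence.
\end{proof}

\section{Appendix}\label{appendix}

\begin{proof}[Proof of Lemma \ref{currents}]
(1) By polynomial approximation and mollification, the two currents agree on all tuples of Lipschitz functions of finitely many coordinates. Let $\{z_k\}$ be dense in a separable closed set $Y$ containing both supports. If $f$ is $L$-Lipschitz, put
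\[
f_{N,m}(y)=\min_{k\le N}\Big(f(z_k)+L\max_{i\le m}|y^i-z_k^i|\Big).
\]
These functions are $L$-Lipschitz and depend on finitely many coordinates. As $m\to\infty$ and then $N\to\infty$, they converge pointwise to a function equal to $f$ on $Y$. The continuity and locality of currents \cite{AK} give the claim.

(2) Pass to a subsequence which realizes the lower limit of the masses. By \cite[Theorem 1.2]{W}, along a further subsequence there are isometric embeddings $\iota_j$ of the supports of $S_j$ into a complete space $Z$ such that $\iota_{j\sharp}S_j$ converges in the flat distance to an integral current $S'$. Lower semicontinuity gives $\mass(S')\le\liminf\mass(S_j)$.

Extend $\iota_j^{-1}$ coordinatewise to uniformly bounded $1$-Lipschitz maps $q_j:Z\to\ell^\infty$. The support of $S'$ is separable. So along a subsequence the coordinates of $q_j$ converge pointwise on it to those of a $1$-Lipschitz map $q$. Put $S=q_\sharp S'$. For cylindrical $\omega$ the functions appearing in $q_j^*\omega$ are uniformly bounded and uniformly Lipschitz. Hence
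\[
\partial S_j(\omega)=\partial(\iota_{j\sharp}S_j)(q_j^*\omega)=\partial S'(q_j^*\omega)+o(1)\to\partial S(\omega).\qedhere
\]
\end{proof}

\end{document}
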